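# Two-sided $p$-cells, nilpotent orbits and the half twist

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$, we embed the set of two-sided $p$-cells of a finite Weyl group into the set of nilpotent coadjoint orbits of the Langlands dual group in characteristic $p$. The half twist acts on each cell by an involution and a shift, and the homological shift is the dimension of the Springer fibre. This gives a strictly monotone analogue of Lusztig's $\mathbf a$-function for $p$-cells and proves the half twist conjectures of Elias–Jensen and Elias–Hogancamp. We also disprove the Elias–Hogancamp conjecture on eigenmaps of the full twist.

## 1. Introduction

Ko, Mazorchuk and Zhang [KMZ] showed that a two-sided cell of a fiat 2-category keeps its adjunctions although it has no identity: the Duflo involutions serve as lax units. The central example is the Hecke category $\mathcal H$, whose simple 2-representations are sorted by its two-sided cells. In characteristic $p$ these are the *$p$-cells*, which are poorly understood. We use Duflo involutions to relate them to geometry.

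We consider two settings.

* **(W)** $W$ is a Weyl group and $k$ is algebraically closed of any characteristic $p\ge0$. Let $G$ be a split reductive group over $\mathbb Z$ of the Langlands dual type, with connected centre and simply connected derived group. Then $\mathcal H$ is the diagrammatic Hecke category [EW2] over $R=k[\mathfrak t^*]$, with the coroots of $G$ as roots. (The $p$-canonical basis depends only on $p$ and the Cartan matrix.)
* **(C)** $W$ is any finite Coxeter group, $k=\mathbb C$, and $\mathcal H$ is the category of Soergel bimodules for the geometric representation.

The indecomposable objects are the $B_w(n)$. We write $\otimes$ as juxtaposition. Put $x\le y$ if a shift of $B_x$ is a summand of some $YB_yY'$. Thus $\{w_0\}$ is the lowest cell. Let $N=\ell(w_0)$, and let $F\in K^b(\mathcal H)$ be the *half twist*, the Rouquier complex of $w_0$.

### Previously known results

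* For Weyl groups in characteristic $0$, two-sided cells correspond to special nilpotent orbits, through associated varieties of primitive ideals [BV, Jo].
* Jensen determined the $p$-cells in type $A$ [Je1]. Following [KM], he attached a *$p$-special* $W$-module to each two-sided $p$-cell by Perron–Frobenius theory [Je2]. The subregular and submaximal $p$-cells are studied in [MRT]. The naive $\mathbf a$-function is not constant on $p$-cells, and no replacement was known [EJ, §1.3].
* Mathas [Ma] described the action of $[F]$ on Kazhdan–Lusztig cells. Elias and Hogancamp conjectured a categorical version, and the existence of eigenmaps for $F^2$, and proved both in type $A$ [EH, Conjectures 4.30 and 4.32]. For Weyl groups in characteristic $0$, the long intertwining functor is exact up to shift on cell subquotients [BFO].
* Elias and Jensen made the analogous half twist conjecture for $p$-cells [EJ, Conjecture 1.5 and §1.4] and proved it in type $C_2$. Its Hecke algebra part, without the monotonicity assertion, was checked by computer in rank $\le6$.

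### New results

In case (W), let $\mathcal N\subset\mathfrak g_k^*$ be the set of linear forms vanishing on the Lie algebra of some Borel subgroup. For $e\in\mathcal N$, let $\mathcal B_e$ be the variety of such Borel subgroups. The *volume polynomial* of a $d$-dimensional subvariety $C$ of the flag variety is $\mathrm{vol}_C(\chi)=(c_1(\mathcal O(\chi))^d\cdot C)/d!$.

Let $(b_w^*)$ be the basis of $\mathbb Q[W]$ dual to the $p$-canonical basis at $v=1$, for the form in which $W$ is orthonormal.

**Theorem A.** *In case (W) there is an injection $\lambda\mapsto\mathbb O_\lambda$ from two-sided $p$-cells to $G$-orbits in $\mathcal N$ with the following properties. Let $e\in\mathbb O_\lambda$ and $d(\lambda)=\dim\mathcal B_e$.*

1. *If $\lambda<\mu$, then $\mathbb O_\mu\subset\overline{\mathbb O}_\lambda\setminus\mathbb O_\lambda$ and $d(\lambda)<d(\mu)$.*
2. *The volume polynomials of the top-dimensional components of $\mathcal B_e$ span the $p$-special module of $\lambda$.*
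3. *For $w\in\lambda$, $d(\lambda)$ is the least $j$ such that $b_w^*$ does not annihilate the $j$-th symmetric power of the rational reflection representation.*

**Theorem B.** *In cases (W) and (C), each two-sided cell $\lambda$ has integers $\mathbf c(\lambda),\mathbf x(\lambda)$ and an involution $\mathrm{Sch}$ preserving its left cells, with the following properties.*

1. *For $w\in\lambda$ and $m\ge1$, the minimal complex of $F^mB_w$ lies in degrees $0,\dots,m\mathbf c(\lambda)$. Its term of degree $m\mathbf c(\lambda)$ is $B_{\mathrm{Sch}^m(w)}(m\mathbf x(\lambda))$. All other terms lie in cells $<\lambda$.*
2. *If $\lambda<\mu$, then $\mathbf c(\lambda)<\mathbf c(\mu)$.*
3. *In case (W), $\mathbf c(\lambda)=d(\lambda)$. In case (C), $\mathbf c(\lambda)=\mathbf a(w_0\lambda)$ and $\mathbf x(\lambda)=\mathbf a(w_0\lambda)-\mathbf a(\lambda)$.*

This proves the half twist conjectures of [EJ] and [EH], including monotonicity. For example, in type $C_2$ with $p=2$ there is a cell $\{s\}$, and $b_s^*=(1-t)s(1-t)$. Theorem A(3) gives $\mathbf c=2$, the value found in [EJ].

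A *$\lambda$-equivalence* is a map $\alpha:\mathbb 1(2\mathbf x(\lambda))[-2\mathbf c(\lambda)]\to F^2$ such that $\alpha B_w$ is invertible modulo lower cells for all $w\in\lambda$. Conjecture 4.32 of [EH] says that one always exists in case (C).

**Theorem C.** *In case (C), suppose $w_0=-1$. If a $\lambda$-equivalence exists, then $\mathbf x(\lambda)\equiv N \pmod 2$. Consequently the conjecture is false in types $H_3,H_4,E_7,E_8$.*

We do not determine the image of $\lambda\mapsto\mathbb O_\lambda$, nor whether the parity condition in Theorem C is sufficient.

## 2. The Hecke category and its modules

The category $\mathcal H$ is Krull–Schmidt. Each object $Y$ has a two-sided dual $Y^*$, and $B_w^*\cong B_{w^{-1}}$ lies in the two-sided cell of $B_w$. There is also a contravariant monoidal duality $\mathbb D$ with $\mathbb D(B_w(n))\cong B_w(-n)$. Every bounded complex has a *minimal complex*, whose differentials lie in the radical.

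Let $\Delta_s=[B_s\to\mathbb 1(1)]$ and $\nabla_s=[\mathbb 1(-1)\to B_s]$, with $B_s$ in degree $0$. By [ARV, §6], their products $\Delta_w,\nabla_w$ along a reduced word depend only on $w$, we have $\Delta_w^{-1}\cong\nabla_{w^{-1}}$, and

$$\bigoplus_n\operatorname{Hom}(\Delta_x,\nabla_y(n)[i])\cong\begin{cases}R&x=y,\ i=0,\\0&\text{otherwise.}\end{cases}\tag{2.1}$$

Thus $F=\Delta_{w_0}$ satisfies $\mathbb DF\cong F^{-1}$, $F\nabla_y\cong\Delta_{w_0y}$ and $\Delta_yF^{-1}\cong\nabla_{yw_0}$.

By induction, the triangles defining $\Delta_s$ and $\nabla_s$ show that every Bott–Samelson object is an iterated extension of objects $\Delta_y(n)$, and also of objects $\nabla_y(n)$.

**Lemma 2.1.** *Conjugation by $F^{\pm1}$ preserves $\mathcal H\subset K^b(\mathcal H)$.*

*Proof.* If $B$ is Bott–Samelson, then $FBF^{-1}$ is an iterated extension both of $\Delta$'s and of $\nabla$'s. So its minimal complex lies in degrees $\ge0$ and in degrees $\le0$. Pass to summands, and apply $\mathbb D$ for $F^{-1}$. ∎

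A *module* is a contravariant $k$-linear functor from $\mathcal H$ to vector spaces. We identify objects of $\mathcal H$ with the projective modules they represent. Let $L_w$ be the simple top of $B_w$. The formula
$$(YAY')(B)=A(Y^*BY'^*)$$
extends the tensor product to an action of $\mathcal H$ on modules by exact functors.

Let $\mathcal A$ be the category of modules of finite length. It has a duality $A^\vee(B)=A(\mathbb DB)^*$, with $L_w^\vee\cong L_w$ and $(YA)^\vee\cong(\mathbb DY)A^\vee$. The definitions give:

> **(2.2)** $L_z$ is a composition factor of some $YL_xY'$ if and only if $z\ge x$. Also, $B_yL_x=0$ unless $y\ge x$.

In particular, the Serre subcategories $\mathcal A_{\ge\lambda}$ and $\mathcal A_{>\lambda}$, defined by composition factors, are stable under $\mathcal H$.

The next lemma uses the construction of Duflo involutions from [MM]. It is the module-theoretic form of their role as lax units in [KMZ].

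**Lemma 2.2.** *Let $x\in\lambda$.*

1. *The module $\mathbb 1$ has a quotient $Q\in\mathcal A_{\ge\lambda}$ such that $B_xQ$ surjects onto $L_x$. In particular, $Q$ has a composition factor in $\lambda$.*
2. *If $y$ is in the left cell of $x$, then $YL_x$ surjects onto $L_y$ for some $Y\in\mathcal H$.*

*Proof.* The projection $B_x\to L_x$ is adjoint to a map $\mathbb 1\to B_x^*L_x$, whose image is not killed by $B_x$. Among the quotients of this image not killed by $B_x$, choose $Q$ of minimal length. Let $L\subset Q$ be simple, so that $B_x(Q/L)=0$.

For $y$ in the left cell of $x$, the objects $B_x$ and $B_y$ kill the same modules. Hence $B_yL\cong B_yQ$ is a nonzero quotient of $B_y$, and so surjects onto $L_y$. Together with (2.2), this proves (1).

By adjunction, $L$ embeds in $B_x^*L_x$. Dualizing, $B_x^*L_x$ surjects onto a shift of $L$. So a shift of $Y=B_yB_x^*$ satisfies (2). ∎

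## 3. The half twist on one cell

Let $\mathcal H_\lambda$ be the quotient of $\mathcal H$ by the morphisms factoring through objects in cells $\not\ge\lambda$. Its modules of finite length form $\mathcal A_{\ge\lambda}$. Sums of the $B_w(n)$ with $w\in\lambda$ form a two-sided ideal $\mathcal I\subset\mathcal H_\lambda$.

**Proposition 3.1.** *There are integers $\mathbf c=\mathbf c(\lambda)$, $\mathbf x=\mathbf x(\lambda)$ and an involution $\mathrm{Sch}$ of $\lambda$ preserving left cells, such that for all $w\in\lambda$*
$$F^{\pm1}B_w\cong B_{\mathrm{Sch}(w)}(\pm\mathbf x)[\mp\mathbf c]\quad\text{in }K^b(\mathcal H_\lambda).$$

*Proof.* Work in $K^b(\mathcal H_\lambda)$. Let $a\le b$ be the extreme degrees of the minimal complex of $FB_w$. They do not depend on $w\in\lambda$. Indeed, each $B_{w'}$ with $w'\in\lambda$ is a summand of some $YB_wY'$, and $FYB_wY'\cong(FYF^{-1})(FB_w)Y'$ with $FYF^{-1}\in\mathcal H$.

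Choose $w$ minimal in $\lambda$ for the left preorder, and let $C$ be the minimal complex of $FB_w$. All its terms lie in the left cell of $w$. Suppose that shifts of $B_x$ and $B_y$ occur in $C^b$ and $C^a$ respectively.

The functor
$$A\longmapsto\operatorname{coker}\big(A(C^{a+1})\to A(C^a)\big)$$
is right exact and is nonzero on a shift of $L_y$. By Lemma 2.2(2), it is nonzero on some $YL_x$. This says that $B_x$ occurs in degree $a$ of the minimal complex $C'$ of $Y^*C$. By Lemma 2.1, $C'\cong FB'$ for some $B'\in\mathcal I$.

After a grading shift of $B'$, the bottom term of $C'$ and the top term of $C$ share an indecomposable summand. Projection followed by inclusion is a chain map $C'\to C[b-a]$. It is not null-homotopic, because all differentials are radical (compare [MO]). Since $F$ is invertible, $\operatorname{Hom}(B',B_w[b-a])\ne0$. Hence $a=b=:\mathbf c$.

Thus $F[\mathbf c]\otimes-$ is a fully faithful endofunctor of $\mathcal I$. It sends $B_w$ to $B_{\mathrm{Sch}(w)}(x_w)$ for a permutation $\mathrm{Sch}$ of $\lambda$. Since $\mathrm{Sch}(w)\le_Lw$ and $\lambda$ is finite, $\mathrm{Sch}$ preserves left cells.

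Applying $\mathbb D$ gives $F^{-1}B_w\cong B_{\mathrm{Sch}(w)}(-x_w)[\mathbf c]$. Hence $\mathrm{Sch}^2=1$ and $x_{\mathrm{Sch}(w)}=x_w$.

Finally, the central element $[F]^2$ of the Hecke algebra acts diagonally on the cell bimodule, with eigenvalues $v^{2x_w}$. Its eigenspaces are sub-bimodules spanned by basis elements. So there is only one, as observed in [EJ]. ∎

Evaluating the complex $F^{\pm1}A$ on $B_w(n)$ amounts to evaluating $A$ on $F^{\mp1}B_w(n)$. This gives:

**Corollary 3.2.** *Let $A\in\mathcal A_{\ge\lambda}$ have a composition factor in $\lambda$. Then $H^i(F^{\pm1}A)\in\mathcal A_{\ge\lambda}$ has a composition factor in $\lambda$ if and only if $i=\pm\mathbf c(\lambda)$.*

## 4. From the Hecke category to coherent sheaves

Sections 4 and 5 concern case (W). We begin over $\mathbb Z$, with $R=\mathbb Z[\mathfrak t^*]$.

Fix a Borel subgroup $\mathbf B\subset G$ with negative roots, and let $\mathfrak u$ be the Lie algebra of its unipotent radical. Let $\Lambda$ be the character lattice and $n=\dim\mathfrak g$. Put
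$$X=G\times^{\mathbf B}(\mathfrak g/\mathfrak u)^*,\qquad \pi:X\to\mathfrak g^*,\qquad\nu:X\to\mathfrak t^*.$$
The scheme $X$ is smooth of relative dimension $n$, with trivial canonical bundle. The map $\pi$ is projective, and $\mathcal O(\chi)$ is $\pi$-ample for regular dominant $\chi$.

The scheme $\mathrm{St}=X\times_{\mathfrak g^*}X$ is the union of pieces $\mathrm{St}_w$ of relative dimension $n$, which are vector bundles over the $G$-orbits in $(G/\mathbf B)^2$. *Generically* will mean over the regular semisimple locus of $\mathfrak g^*_{\mathbb Q}$. There $\pi$ is the pullback of the $W$-torsor $\mathfrak t^*_{\rm reg}\to\mathfrak t^*_{\rm reg}/W$, and $\mathrm{St}_w$ is the graph of $w$.

A *kernel* is an object of $D^b\mathrm{Coh}(X\times X)$ supported on $\mathrm{St}$. Kernels have a convolution product $*$ with unit $\mathcal O_{\rm diag}$. They act on $D^b\mathrm{Coh}(X)$ by $E*P=Rp_{2*}(p_1^*E\otimes^LP)$. Let $\vartheta_\chi=\mathcal O_{\rm diag}(\chi)$.

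### 4.1. Rank one

Let $s$ be a simple reflection, with root $\alpha$ and parabolic subgroup $P_s$. Consider
$$q:X\to X_s=G\times^{P_s}(\mathfrak g/\mathfrak u_s)^*.$$
The Levi subgroup of $P_s$ is $GL_2$ times a torus. Smooth-locally, $q$ is the map sending a $2\times2$ matrix with an invariant line to the matrix. The following standard facts come from this model.

**(R1)** Away from the scalar matrices, whose preimage has codimension $2$ in $X$, the map $q$ is finite and flat, and $R$ generates $\mathcal O_X$ over $\mathcal O_{X_s}$. Elements of $R^s$ are functions on $X_s$.

**(R2)** $X$ is a divisor of class $\mathcal O(\alpha)$ in the $\mathbb P^1$-bundle $X_s\times_{G/P_s}G/\mathbf B$. The functor $Lq^*Rq_*$ has kernel $\theta_s=\mathcal O_{X\times_{X_s}X}$. Hence $\mathcal O(\chi)*\theta_s$ is the cone of $I(\chi-\alpha)\to I(\chi)$, where $I(\chi)$ is the complex of bundles associated with $R\mathrm{Ind}_{\mathbf B}^{P_s}\chi$. Its equivariant class is $[\mathcal O(\chi)]+[\mathcal O(s\chi)]$.

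**(R3)** $X\times_{X_s}X$ is the union of the diagonal and a component $Z_s$. Both projections $Z_s\to X$ are blow-ups with smooth centre of codimension $2$. The kernel $\sigma_s=\mathcal O_{Z_s}$ satisfies $\mathcal O*\sigma_s\cong\mathcal O$ and is invertible. There are exact sequences
$$0\to\mathcal O_{\rm diag}\to\theta_s\to\sigma_s\to0,\qquad 0\to\sigma_s^{-1}\to\theta_s\to\mathcal O_{\rm diag}\to0.\tag{4.1}$$
Moreover, $\sigma_s$ commutes with $\vartheta_\chi$ if $\langle\chi,\alpha^\vee\rangle=0$, and $\vartheta_\chi\cong\sigma_s*\vartheta_{\chi-\alpha}*\sigma_s$ if $\langle\chi,\alpha^\vee\rangle=1$.

For (R3) see [BR, §1]. Only the case of $SL_2$ is needed, and it is proved there over $\mathbb Z$.

### 4.2. Braid relations and the Cohen–Macaulay property

Bezrukavnikov and Riche [BR] prove the next lemma after inverting $2$ in type $F_4$ and $3$ in type $G_2$. We adapt their argument to $\mathbb Z$.

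**Lemma 4.1.** *The kernels $\sigma_s$ satisfy the braid relations.*

*Proof.* Fix a regular dominant $\chi$. In the $G$-equivariant derived category of $X$, let $\mathcal D$ be generated by the $\mathcal O(\chi')$ with $\chi'$ in the convex hull of $W\chi$, congruent to $\chi$ modulo roots, and not in $W\chi$.

By (R2) and (4.1), each $\sigma_s^{\pm1}$ preserves $\mathcal D$. They also show that $\mathcal O(\chi')*\sigma_s^{-1}\cong\mathcal O(s\chi')$ modulo $\mathcal D$ when $\chi'\in W\chi$ and $\langle\chi',\alpha^\vee\rangle>0$.

For a generator $\mathcal O(\chi')$ of $\mathcal D$,
$$\operatorname{Ext}^\bullet_G(\mathcal O(\chi'),\mathcal O(\chi))=H^\bullet\big(\mathbf B,\operatorname{Sym}(\mathfrak g/\mathfrak u)\otimes(\chi-\chi')\big)=0,$$
since all weights of the coefficient module are nonzero sums of positive roots. So $\mathcal O(\chi)\in\mathcal D^\perp$.

Given reduced words $s_1\cdots s_l=t_1\cdots t_l$, put
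$$P=\sigma_{s_1}^{-1}*\cdots*\sigma_{s_l}^{-1}*\sigma_{t_l}*\cdots*\sigma_{t_1}.$$
The objects $\mathcal O(\chi)*P$ and $\mathcal O(\chi)$ lie in $\mathcal D^\perp$ and are isomorphic modulo $\mathcal D$. Hence they are isomorphic.

This holds for all regular dominant $\chi$. By Serre's theorems, $P$ is therefore a sheaf, flat over the second factor, with fibres of length one. So it is a line bundle on a section of $p_2$. This section is generically the diagonal, hence is the diagonal. The line bundle is trivial because $\mathcal O(\chi)*P\cong\mathcal O(\chi)$. ∎

Write $\sigma_w$ for the product along a reduced word. In [BR, §2] these kernels are shown to be Cohen–Macaulay when $p$ exceeds the Coxeter number. We need all $p$. The proof uses the idea of Wakimoto filtrations from [AB].

**Proposition 4.2.** *Each $\sigma_w^{\pm1}$, and each product $\theta_{\underline w}=\theta_{s_1}*\cdots*\theta_{s_l}$, is a Cohen–Macaulay sheaf of codimension $n$ on $X\times X$.*

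*Proof.* By (R3) and Lemma 4.1, the $\sigma_s$ and $\vartheta_\chi$ satisfy the Bernstein presentation of the braid group of $W\ltimes\Lambda$. So we have kernels $\sigma_x$ for $x\in W\ltimes\Lambda$, with $\vartheta_\chi=\sigma_{t_\chi}$ for dominant $\chi$. We use three standard facts about this group.

* (a) Every affine simple generator is conjugate to a finite one [BM, §2.1].
* (b) For $\chi$ regular dominant and $w\in W$, we have $\vartheta_\chi\sigma_w^{-1}=\sigma_{t_\chi w^{-1}}$, because $\ell(t_\chi w^{-1})=\ell(t_\chi)-\ell(w)$.
* (c) For $x=wt_\chi$ put $u_x=\sigma_w\vartheta_\chi$. For each affine simple $s$, the element $u_{sx}$ is $\sigma_su_x$ or $\sigma_s^{-1}u_x$. For $\omega$ of length zero, $u_{\omega x}=\sigma_\omega u_x$. This is the alcove walk formula [Mac, Ch. 3; Gö].

Let $\mathcal P$ be the closure under extensions of the kernels $u_x[i]$ with $i\ge0$. By (4.1) and (a), each affine generator $\sigma_s$ is an iterated extension of $\sigma_s^{-1}$, $\mathcal O_{\rm diag}$ and $\mathcal O_{\rm diag}[1]$. So (c) gives $\sigma_s*\mathcal P\subset\mathcal P$ and $\sigma_\omega*\mathcal P\subset\mathcal P$.

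By (b), it follows that $\vartheta_\chi*\sigma_w^{\pm1}\in\mathcal P$ for regular dominant $\chi$. Each $\mathcal O*u_x$ is a line bundle, so $\mathcal O(\chi)*\sigma_w^{\pm1}$ lies in degrees $\le0$. Taking $\chi$ large, $\sigma_w^{\pm1}$ lies in degrees $\le0$.

Since $\omega_X$ is trivial, the duality $R\mathcal Hom(-,\mathcal O)[n]$ commutes with convolution. By the adjunction formula it exchanges $\sigma_s$ and $\sigma_s^{-1}$. Hence it exchanges $\sigma_w$ and $\sigma_{w^{-1}}^{-1}$. As $\mathrm{St}$ has codimension $n$, it sends kernels in degrees $\le0$ to kernels in degrees $\ge0$. Thus $\sigma_w^{\pm1}$ and its dual are both sheaves, so they are Cohen–Macaulay.

Finally, (4.1) shows by induction that $\theta_{\underline w}$ is an iterated extension of kernels $\sigma_y$. ∎

The associated points of these sheaves are therefore generic points of $\mathrm{St}$. So the sheaves are flat over $\mathbb Z$, a section vanishing generically is zero, and $\operatorname{supp}\sigma_w=\overline{\mathrm{St}}_w$.

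### 4.3. The functor

Let $BS_{\underline w}=R\otimes_{R^{s_1}}\cdots\otimes_{R^{s_l}}R$. The sheaf $\theta_{\underline w}$ is the direct image of the structure sheaf of the derived fibre product $X\times_{X_{s_1}}\cdots\times_{X_{s_l}}X$. Pulling back functions along $\nu$ in each factor gives a map
$$\epsilon:BS_{\underline w}\to\Gamma(\theta_{\underline w})^G.$$
Generically, $\epsilon$ identifies $\theta_{\underline w}$ with $BS_{\underline w}\otimes_{R^W}\mathcal O_{\mathfrak g^*}$.

**Proposition 4.3.** *For each bimodule map $f:BS_{\underline w}\to BS_{\underline y}$ there is a unique map $\Phi(f):\theta_{\underline w}\to\theta_{\underline y}$ with $\Phi(f)\epsilon=\epsilon f$. It is $G$-equivariant.*

*Proof.* The map exists generically, and any extension is unique and equivariant. The maps $f$ for which it extends are closed under composition and under tensoring with $B_s$ on either side. By rigidity, it suffices to treat maps from $R$ and maps to $R$.

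Let $f:R\to BS_{\underline y}$. The ideal of the diagonal kills $\epsilon f(1)$ generically, hence everywhere. So this section defines $\Phi(f)$.

Let $f:BS_{\underline w}\to R$. By (R1) and induction on the word, the image of $\epsilon$ generates $\theta_{\underline w}$ over each point of codimension $\le1$ of the first factor $X$. Therefore the generic map $\theta_{\underline w}|_{\rm diag}\to\mathcal O_X$ is regular in codimension one. As $X$ is normal, it is regular. ∎

Precompose with the functor from diagrams to bimodules, change base to $k$, and pass to summands. This gives an additive functor $\Phi:\mathcal H\to\mathrm{Coh}^G(\mathrm{St}_k)$, forgetting grading shifts. (In characteristic $0$, compare [Be].)

From now on all schemes are over $k$. Extend $\Phi$ termwise to $K^b(\mathcal H)$. For any complex $C$,
$$\Phi(B_sC)\cong\theta_s*\Phi(C),\quad\Phi(CB_s)\cong\Phi(C)*\theta_s,\quad\Phi(\nabla_s^{\pm1}C)\cong\sigma_s^{\pm1}*\Phi(C).\tag{4.2}$$
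Indeed, $q$ is surjective and $Lq^*Rq_*\theta_{\underline w}$ is a sheaf. So $\theta_{\underline w}$ is $q_*$-acyclic and $q_*\theta_{\underline w}$ is $q^*$-acyclic, and convolution with $\theta_s$ is computed termwise. The map $B_s\to\mathbb 1(1)$ becomes the counit of $q^*q_*$. By (4.1) this gives the formula for $\nabla_s^{-1}=\Delta_s$, and the one for $\nabla_s$ follows.

## 5. Associated varieties

Let $\mathcal Z\subset\mathrm{St}$ be the locus where $\nu$ vanishes. Its components are the closures $\mathcal Z_w$ of the conormal bundles $\mathrm{St}_w\cap\mathcal Z$. They all have dimension $2N$. Put
$$\Psi(C)=\Phi(FC).$$

Let $[\mathcal A]$ be the rational Grothendieck group of $\mathcal A$, with grading shifts forgotten. The pairing $\langle B,A\rangle=\sum_m\dim A(B(m))$ identifies it with the bimodule $\mathbb Q[W]$, so that $[L_w]=b_w^*$.

**Proposition 5.1.** *Every $A\in\mathcal A$ has a finite resolution by objects of $\mathcal H$. The functor $\Psi$ is exact on $\mathcal A$, and sends nonzero modules to nonzero Cohen–Macaulay sheaves of dimension $2N$ supported on $\mathcal Z$. Taking support cycles gives an isomorphism $[\mathcal A]\cong\bigoplus_w\mathbb Q[\mathcal Z_w]$.*

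*Proof.* For $B\in\mathcal H$, the complex $FB$ is a summand of an iterated extension of $\Delta$'s. So $\Psi(B)$ is a sheaf, and $\Psi$ preserves the property of lying in degrees $\le0$.

Let $\kappa\in K^b(\mathcal H)$ be the Koszul complex on the linear generators of $R$, and put $M_y=F^{-1}\nabla_{w_0y}\kappa$. By (2.1), $\bigoplus_m\operatorname{Hom}(\nabla_x,M_y(m)[i])$ is $k$ if $x=y$ and $i=0$, and is zero otherwise.

Using $\nabla$-filtrations of Bott–Samelson objects, we see that $M_y$ is a module of finite length in degree $0$, with $[M_y]=y$. Up to shifts, its factors are $L_y$, once, and modules $L_x$ with $x$ above $y$ in the Bruhat order. Since $H^0(\nabla_x)$ surjects onto $L_x$, the socle of $M_y$ is a shift of $L_y$. So there is an exact sequence
$$0\to L_y(m)\to M_y\to M'\to0.$$

The object $\Psi(M_y)$ is the Koszul complex of the Cohen–Macaulay sheaf $\sigma_{w_0y}$ on the $n-2N$ coordinates of $\nu$. These cut its support down to dimension $2N$, so they form a regular sequence. Hence $\Psi(M_y)$ is a Cohen–Macaulay sheaf of dimension $2N$.

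By descending induction on the Bruhat order, $M'$ has a finite resolution, and $\Psi(M')$ is zero or a Cohen–Macaulay sheaf of dimension $2N$. Then $L_y$ has a finite resolution, so $\Psi(L_y)$ lies in degrees $\le0$. It is therefore the kernel of a surjection $\Psi(M_y)\to\Psi(M')$. By the depth lemma it is zero or Cohen–Macaulay of dimension $2N$. This completes the induction and gives exactness.

The support of $\Psi(M_y)$ consists of $\mathcal Z_{w_0y}$ and components lower in the Bruhat order. So the cycle map is an isomorphism, and in particular $\Psi(L_y)\ne0$. ∎

Let $V(A)=\pi(\operatorname{supp}\Psi(A))\subset\mathcal N$. Lemma 2.1 and a comparison of classes give $FB_s\cong B_{w_0sw_0}F$. So (4.2) gives $V(YAY')\subset V(A)$. By (2.2), $V(\lambda):=V(L_w)$ is independent of $w\in\lambda$, and
$$\lambda\le\mu\ \Longrightarrow\ V(\mu)\subset V(\lambda).\tag{5.1}$$

Call $V\subset\mathcal N$ *relevant* if it is the image of some $\mathcal Z_w$. Let $\eta$ be its generic point and $d=\dim\mathcal B_{\bar\eta}$. The geometric fibre of $\mathcal Z$ over $\eta$ is $\mathcal B_{\bar\eta}\times\mathcal B_{\bar\eta}$. Since $\mathcal Z$ has pure dimension $2N$,
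$$\dim V+2d=2N.\tag{5.2}$$
Let $P_V$ be the $\mathbb Q$-span of the volume polynomials of the $d$-dimensional components of $\mathcal B_{\bar\eta}$.

Suppose a sheaf $\mathcal G$ on $\mathcal Z$ is supported over a closed set having $V$ as a component. Take the Euler characteristic of $\mathcal G\otimes\mathcal O(\chi,\chi')$, measured by length at $\eta$. It is a polynomial in $(\chi,\chi')$. Let $\mathrm{vol}_V(\mathcal G)$ be its part of degree $2d$. By asymptotic Riemann–Roch,
$$\mathrm{vol}_V(\mathcal G)=\sum_{C,C'}m_{C,C'}\,\mathrm{vol}_C(\chi)\,\mathrm{vol}_{C'}(\chi'),\tag{5.3}$$
where $m_{C,C'}\ge0$ is the geometric multiplicity along the $2d$-dimensional component $C\times C'$. This depends only on the $2N$-dimensional cycle of $\mathcal G$. It is positive at regular dominant weights if some component of that cycle has image $V$.

The next lemma is the usual Steinberg variety argument (compare [CG, Ch. 3]), in a form valid in every characteristic.

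**Lemma 5.2.** *The spaces $P_V$ are irreducible and pairwise non-isomorphic $W$-modules.*

*Proof.* Convolution with $\theta_s$ preserves the filtration of the Grothendieck group of sheaves on $\mathcal Z$ by dimension of support. This is clear for $q_*$. By (R2), $q^*$ is pullback to a $\mathbb P^1$-bundle followed by intersection with a Cartier divisor, so it holds for $q^*$ too.

Hence the $\theta_s$ act on both sides of $\bigoplus\mathbb Q[\mathcal Z_w]$. By Proposition 5.1 and (4.2), this is the regular bimodule $\bigoplus_EE\boxtimes E$, with $\theta_s$ acting as $1+s$. Here the left action is twisted by conjugation by $w_0$. This does not affect isomorphism classes, and we suppress it.

The cycles lying over $V$ form a sub-bimodule $K_V$. By (R2) and the projection formula, $\mathrm{vol}_V$ is a bimodule map on $K_V$. By (5.3), its image is $P_V\boxtimes P_V$, and it kills $K_{V'}$ for $V'\subsetneq V$.

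Thus the $P_V\boxtimes P_V$ are quotients of distinct layers of one filtration of $\bigoplus_EE\boxtimes E$. Both assertions follow. ∎

**Proposition 5.3.** *Each $V(\lambda)$ is irreducible and determines $\lambda$. The module $P_{V(\lambda)}$ is the $p$-special module of $\lambda$.*

*Proof.* Let $V$ be a component of $V(\lambda)$. It is relevant by Proposition 5.1. The bimodule map
$$\mathrm{vol}_V\circ\Psi:[\mathcal A_{\ge\lambda}]\to P_V\boxtimes P_V$$
is nonzero on every module with a factor in $\lambda$, so it is surjective.

By (2.2), $[B_x]$ kills $P_V$ unless $x\ge\lambda$. By Lemma 2.2(1), it does not kill $P_V$ if $x\in\lambda$. So $\lambda$ is the least cell that does not annihilate $P_V$. Hence $V$ determines $\lambda$.

By (5.1), it follows that $V\not\subset V(\mu)$ for $\mu>\lambda$. So our map factors through $[\mathcal A_{\ge\lambda}]/[\mathcal A_{>\lambda}]$.

We now use Perron–Frobenius theory, as in [KM]. Put $Y=\bigoplus_wB_w$. On this quotient, $A\mapsto YAY$ has a strictly positive matrix. So it has a positive eigenvector $u$, whose eigenvalue is the spectral radius and is algebraically simple. By positivity, $\mathrm{vol}_V\Psi(u)\ne0$. Thus $P_V\boxtimes P_V$ is the unique constituent carrying this eigenvalue.

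This characterizes $P_V$ as the $p$-special module. In particular $P_V$ is independent of the component $V$. By Lemma 5.2, there is only one component. ∎

**Proof of Theorem A.** The group $G$ has finitely many orbits on $\mathcal N$ in every characteristic; the last cases are in [Xu]. So the irreducible closed $G$-stable set $V(\lambda)$ is the closure of an orbit $\mathbb O_\lambda$. Injectivity, (1) and (2) follow from Proposition 5.3, (5.1) and (5.2).

For (3), write $d=d(\lambda)$ and $b_w^*=\sum_ym_yy$. Since $\mathrm{vol}_{V(\lambda)}\Psi(L_w)\ne0$, the element $b_w^*$ does not kill $P_{V(\lambda)}$. This module occurs in degree $d$.

Conversely, consider the equivariant complex $\mathcal O(\chi)*\Psi(L_w)$. It is supported on the preimage of $V(\lambda)$ in $\nu^{-1}(0)=T^*(G/\mathbf B)$. An orbit $\mathbb O'\subset V(\lambda)$ has fibres of some dimension $d'\ge d$, with $\dim\mathbb O'+2d'\le2N$. So this preimage has codimension $\ge d$ in $T^*(G/\mathbf B)$.

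By (R2) and the description of $\Psi(M_y)$, the class of the complex in $K^G(T^*(G/\mathbf B))=\mathbb Z[\Lambda]$ is
$$\sum_ym_y\,e^{y^{-1}w_0\chi}.$$
Restrict to a cotangent space. This expression is then the numerator of the torus-equivariant Hilbert series of a complex supported in codimension $\ge d$. So it vanishes to order $\ge d$ at the identity.

Thus $\sum_ym_y(y^{-1}w_0\chi)^j=0$ for all $\chi$ and all $j<d$. Such powers span $\operatorname{Sym}^j\Lambda_{\mathbb Q}$, which is self-dual. So $b_w^*$ kills it. Finally, $\Lambda_{\mathbb Q}$ differs from the reflection representation by trivial summands, which do not change the least $j$. ∎

## 6. Proof of Theorem B

### The shift in case (W)

Write $\mathbf c=\mathbf c(\lambda)$ and $d=d(\lambda)$. Let $U\subset\mathfrak g^*$ be the complement of $\overline{\mathbb O}_\lambda\setminus\mathbb O_\lambda$. Restrict sheaves to $X\times\pi^{-1}(U)$. Left convolution commutes with this restriction.

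By Theorem A, a module $A\in\mathcal A_{\ge\lambda}$ has $\Psi(A)\ne0$ there exactly when it has a factor in $\lambda$.

Take $Q$ from Lemma 2.2, and put $\mathcal T=\Psi(\mathbb 1)=\sigma_{w_0}^{-1}$. By (4.2), Proposition 5.1 and Corollary 3.2,
$$\mathcal T^{\pm1}*\Psi(Q)\cong\mathcal G_\pm[\mp\mathbf c]\quad\text{on }X\times\pi^{-1}(U).$$
Here $\mathcal G_\pm$ are nonzero Cohen–Macaulay sheaves of dimension $2N$, supported over $\mathbb O_\lambda$.

*Upper bound.* Both $\mathcal T$ and $\Psi(Q)$ are sheaves. Their convolution is the direct image of a complex in degrees $\le0$, under a map whose fibres on the support have dimension $\le d$. Hence $\mathbf c\le d$.

*Lower bound.* The surjection $\mathbb 1\to Q$ gives a surjection $\mathcal T\to\Psi(Q)$, because $\Psi$ preserves complexes in degrees $\le-1$. Convolving with $\mathcal T^{-1}$ gives
$$\operatorname{Ext}^{\mathbf c}(\mathcal O_{\rm diag},\mathcal G_-)\ne0.$$
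The diagonal meets $\operatorname{supp}\mathcal G_-$ in dimension at most $\dim\mathbb O_\lambda+d=2N-d$. Since $\mathcal G_-$ is Cohen–Macaulay, it has depth $\ge d$ along the diagonal. So these Ext groups vanish in degrees $<d$. Hence $\mathbf c\ge d$.

This proves (3) in case (W), and Theorem A(1) gives (2).

### The shift in case (C)

We use the standard properties of $\mathbf a$ in [Lu, Chs. 13–15], which hold by [EW1]. By [EW1, §6], the $i$-th term of the minimal complex of $F$ is a sum of objects $B_y(i)$.

By the Kazhdan–Lusztig inversion formula, the multiplicity of $B_y(i)$ is the coefficient of $v^i$ in the Kazhdan–Lusztig polynomial $h_{1,w_0y}\in\mathbb Z[v]$. It vanishes for $i<\mathbf a(w_0y)$. It is nonzero for $i=\mathbf a(w_0y)$ when $w_0y$ is a Duflo involution.

Put $j=\mathbf a(w_0\lambda)$. Multiplication by $w_0$ reverses the cell order, and $\mathbf a$ is strictly decreasing on it. So in $\mathcal H_\lambda$ the complex $F$ starts in degree $j$, where it contains $B_y(j)$ for some $y\in\lambda$.

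Let $z$ be the Duflo involution in the left cell of $y$. The degree $j$ term of $FB_z$ contains $B_y(j-\mathbf a(\lambda))$. All summands in degree $j+1$ have grading shift at least $j+1-\mathbf a(\lambda)$. So this summand survives in the minimal complex. Proposition 3.1 now gives (3), and (2) follows.

### The minimal complex

We prove (1) by induction on $\lambda$. Let $C$ be the minimal complex of $F^mB_w$. It lies in degrees $\ge0$ and in cells $\le\lambda$.

It stays minimal in $\mathcal H_\lambda$. So by Proposition 3.1, its only summand in $\lambda$ is $B_{\mathrm{Sch}^m(w)}(m\mathbf x(\lambda))$, in degree $m\mathbf c(\lambda)$.

Let $t\ge m\mathbf c(\lambda)$ be the top degree of $C$. Suppose a shift of $B_y$ occurs in $C^t$, with $y\in\mu<\lambda$. Then $H^t(C)$ surjects onto a shift of $L_y$. Since $L_yB_y^*\ne0$, we get $H^t(F^mB_wB_y^*)\ne0$.

But $B_wB_y^*$ lies in cells $\le\mu$. Induction and (2) give $t\le m\mathbf c(\mu)<m\mathbf c(\lambda)$, a contradiction. So $C^t$ lies in $\lambda$, which proves (1). ∎

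## 7. Proof of Theorem C

We compute one sign in two ways. Write $\mathbf x=\mathbf x(\lambda)$ and $\Sigma=\mathbb 1(2\mathbf x)[-2\mathbf c(\lambda)]$. Let $\alpha:\Sigma\to F^2$ be a $\lambda$-equivalence.

**Step 1: commuting with $F$.** As a complex of bimodules, $F$ has cohomology only in degree $0$. This cohomology is the twisted bimodule $R_{w_0}(-N)$, with a generator $g$ of internal degree $N$.

For $B\in\mathcal H$, Lemma 2.1 shows that the natural truncation maps
$$FBF^{-1}\longleftarrow\tau_{\le0}(FBF^{-1})\longrightarrow H^0(FBF^{-1})=R_{w_0}BR_{w_0}$$
are homotopy equivalences. Since $w_0=-1$, the map $m\mapsto\mathrm i^{\deg m}m$, with $\mathrm i=\sqrt{-1}$, is a natural isomorphism $R_{w_0}BR_{w_0}\cong B$.

Apply these maps termwise and totalize. We obtain an isomorphism $b_C:FC\to CF$ of exact functors of $C\in K^b(\mathcal H)$. On cohomology it is
$$g\otimes m\mapsto\mathrm i^{\deg m}\,m\otimes g.$$

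An endomorphism of a power of $F$ is a scalar, which can be read on cohomology. So $b_{F^2}=(-1)^N$ and $b_\Sigma=(-1)^{\mathbf x}$. Naturality with respect to $\alpha$ gives
$$F\alpha=(-1)^{N+\mathbf x}\,\alpha F.\tag{7.1}$$

Now apply $b$ twice and compose with the natural automorphism $(-1)^{\deg}$. This gives $\beta_C:F^2C\to CF^2$, which on cohomology is $g\otimes g\otimes m\mapsto m\otimes g\otimes g$. Thus $\beta_F$ and $\beta_{\mathbb 1(n)}$ are identities.

For $C,C'\in\mathcal H$ we have $\beta_{CC'}=(C\beta_{C'})(\beta_CC')$. Indeed, by Lemma 2.1 such maps are determined by their effect on cohomology.

**Step 2: a unipotent automorphism.** For $C\in K^b(\mathcal H)$ and $B\in\mathcal I$, define in $K^b(\mathcal H_\lambda)$
$$\gamma_{C,B}=(C\alpha B)^{-1}\circ(\beta_CB)\circ(\alpha CB).$$
Removing the shift $\Sigma$, we regard it as an automorphism of $CB$. It is natural in both variables, and is the identity for $C=\mathbb 1(n)$. We claim that it is always unipotent.

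First take $\gamma=\gamma_{B_s,B_w}$. By naturality, it fixes the maps $B_w(-1)\to B_sB_w$ and $B_sB_w\to B_w(1)$.

If $sw<w$, then $B_sB_w\cong B_w(-1)\oplus B_w(1)$, and these maps are split injective and split surjective respectively. So $\gamma-1$ lies in the radical.

If $sw>w$, then $B_sB_w$ is a sum of unshifted objects $B_y$ with $sy<y$. Each component $B_sB_w\to B_y$ of $\gamma-1$ factors through the cone $\nabla_sB_w$. But
$$\operatorname{Hom}(\nabla_sB_w,B_y)=\operatorname{Hom}(B_w,\Delta_sB_y)=\operatorname{Hom}(B_w,B_y(-1))=0$$
by [EW1]. So $\gamma=1$.

For $C,C'\in\mathcal H$ we have $\gamma_{CC',B}=(C\gamma_{C',B})\circ\gamma_{C,C'B}$, and the two factors commute by naturality. This proves the claim for Bott–Samelson objects. Unipotence passes to summands and cones, so the claim holds for all $C$.

**Step 3: conclusion.** By (7.1), $\gamma_{F,B_w}$ is the scalar $(-1)^{N+\mathbf x}$ on the nonzero object $FB_w$. It is unipotent, so $\mathbf x\equiv N\pmod2$.

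In types $H_3$ and $E_7$ we have $N=15$ and $63$, and there are $7$ and $35$ two-sided cells. So the involution $\lambda\mapsto w_0\lambda$ fixes a cell, and that cell has $\mathbf x=0$.

In types $H_4$ and $E_8$ we have $N=60$ and $120$. There are cells with $(\mathbf a(\lambda),\mathbf a(w_0\lambda))=(3,18)$ and $(11,26)$ respectively, and these have $\mathbf x=15$.

In all four types $w_0=-1$ and the parity condition fails. ∎
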